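\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{stmaryrd}
\usepackage{hyperref}
\usepackage[left=3.5cm,right=3.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\bsep}{\beta_{\rm sep}}
\newcommand{\llb}{\llbracket}
\newcomman\newcommand{\rrb}{\rrbracket}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[A Noether bound for reductive groups]{From the Davenport constant of a box\\ to a Noether bound for reductive groups}
\author{Claude}
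\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 13A50;Secondary: 11B75, 14L24}
\keywords{Binary forms, Davenport constant, degree bound, Noether number, Steinitz lemma}

\begin{abstract}
The Davenport constant of a finite set of lattice points is the largest degree of a minimal generator for the invariants of a torus, and Plagne and Tringali bounded it for boxes by means of the Steinitz lemma. We prove a Steinitz lemma for an arbitrary connected reductive group. It implies that the invariants of any complex reductive group $G\subseteq\GL(V)$ of dimension $N$ are generated in degree at most $(2N)^{4N}\deg G$. For finite groups this is Noether's bound. In general it is linear in $\deg G$ and does not involve $\dim V$, whereas Derksen's bound is quadratic in $\deg G$ and grows with the dimension of the invariant ring. For any system of binary forms of degree at most $d$ we obtain the bound $(d+1)(d+2)(2d+3)/6$, in place of Jordan's $d^6$.
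\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a finite subset of an abelian group $A$. A non-empty finite sequence of elements of $X$, taken without regard to order, is a \emph{minimal zero-sum sequence} if its sum is $0$ and none of its non-empty proper subsequences has sum $0$. The \emph{Davenport constant} $\DD(X)$ is the largest length of such a sequence.

Now let $G$ be a complex reductive group, not necessarily connected, and let $V\neq 0$ be a representation of $G$. Representations are always rational and finite-dimensional. We write $R=\bigoplus_{k\ge0}R_k$ for the ring of polynomial functions on $V$ and $R^G$ for its subring of invariants. The \emph{Noether number} $\beta(G,V)$ is the least $k$ such that $R^G$ is generated by its elements of degree at most $k$.

The first notion is the commutative case of the second. Suppose that $G$ is diagonalizable with character group $A$, and that there is one variable of weight $w$ for each $w\in X$. Then the invariant monomials correspond to the zero-sum sequences over $X$, and $\beta(G,V)=\DD(X)$. See \cite{CDG} for a survey of this correspondence.

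Two estimates are basic for the Davenport constant. The first is $\DD(X)\le|A|$ for finite $A$, which holds because the partial sums of a minimal zero-sum sequence are distinct. The second concerns $A=\ZZ^r$. Here one begins by ordering the sequence, using the Steinitz lemma \cite{GS}, so that its partial sums stay in a bounded region. This method goes back to Diaconis, Graham and Sturmfels \cite{DGS}. Plagne and Tringali \cite[Theorem 5]{PT} combined it with a construction and showed in particular that
\begin{equation}\label{eq:box}
(2m-1)^r\le \DD(\llb -m,m\rrb^r)\le(2rm+1)^r .
\end{equation}
See \cite{GP1,GP2,KOW} for recent work on such sets. Thus, for a given torus, the Noether number is controlled by the volume occupied by the weights, however many variables there are.

The first estimate has a classical non-commutative counterpart: Noether \cite{No} proved that $\beta(G,V)\le|G|$ for every finite group $G$. We know of no comparable counterpart of the second. The natural substitute for $|G|$, when $G\subseteq\GL(V)$, is the \emph{degree} $\deg G$. This is the number of points in which $G$ meets a generic affine subspace of $\End(V)$ of codimension $\dim G$. It equals $|G|$ if $G$ is finite. For a torus of rank $r$ it is $r!$ times the volume of the convex hull of $0$ and the weights, and Wehlau \cite{We} bounded the Noether number of a torus in terms of this volume.

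For other infinite groups the known bounds are much weaker. In the 1870s Jordan \cite{Jo} showed that the invariants of binary forms of degree at most $d$, where $d\ge2$, are generated in degree at most $d^6$. As far as we know, this exponent has not been lowered. For connected semisimple groups the first explicit bound, of factorial size, is due to Popov \cite{Po}. The best general bound known to us is Derksen's \cite{De}:
\begin{equation}\label{eq:derksen}
\beta(G,V)\le\max\Big\{2,\ \tfrac38\,\dim(R^G)\,\sigma(G,V)^2\Big\},\qquad \sigma(G,V)\le\deg G .
\end{equation}
Here $\sigma(G,V)$ is the least $k$ such that the homogeneous invariants of degrees $1,\dots,k$ cut out the \emph{nullcone}, the common zero set of all homogeneous invariants of positive degree. An account of these results is given in \cite[Chapter 4]{DK}.

The purpose of this paper is to carry the proof of the upper bound in \eqref{eq:box} over to all reductive groups.

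\section{New results}

Our main result extends Noether's bound, up to a factor depending only on the dimension of the group.

\begin{theorem}\label{th:main}
Let $G\subseteq\GL(V)$ be a complex reductive group of dimension $N$. Then, with the convention $0^0=1$,
$$
\beta(G,V)\le(2N)^{4N}\deg G .
$$
\end{theorem}

For each $N$, the linear dependence on $\deg G$ is best possible. If $N=0$ this is shown by cyclic groups. If $N\geq1$ it follows from \eqref{eq:box}, since the torus with set of weights $\llb -m,m\rrb^N$ has degree $N!\,(2m)^N$. We have not tried to optimize the constant, and for tori the theorem gives nothing new.

The next statement is the analogue of the upper bound in \eqref{eq:box}. Let $\bsep(G,V)$ be the least $k$ such that any two points of $V$ which are separated by an invariant are separated by one of degree at most $k$. Clearly $\sigma\le\bsep\le\beta$.

\begin{theorem}\label{th:box}
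Let $G$ be a connected reductive group of dimension $N$ and rank $r$, and fix a norm on the real span of the characters of a maximal torus. There is a constant $C$ such that, for every $m\ge1$ and every representation $V$ whose weights have norm at most $m$,
$$
\beta(G,V)\le Cm^{N}\qquad\text{and}\qquad \sigma(G,V)\le\bsep(G,V)\le Cm^{(N+r)/2}.
$$
\end{theorem}

In this situation \eqref{eq:derksen} gives $\beta=O(m^{2N}\dim V)$ and $\sigma=O(m^N)$. For $\SL_2$ we can be completely explicit.

\begin{theorem}\label{th:binary}
Let $V$ be a direct sum of any number of spaces of binary forms, each of degree at most $d$. Then
$$
\beta(\SL_2,V)\le\frac{(d+1)(d+2)(2d+3)}6 .
$$
Moreover $\sigma(\SL_2,V)\le(d+1)(d+2)/2$ and $\bsep(\SL_2,V)<(d+1)(d+2)$.
\end{theorem}

For $d\geq1$ the first bound also holds for the algebra of covariants of $V$, which is the algebra of invariants of $V\oplus\CC^2$. For a single form in more variables, our bound on $\sigma$ leads to an exponent smaller than the dimension of the group.

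\begin{corollary}\label{cor:forms}
For fixed $n\ge2$, the $\SL_n$-invariants of a form of degree $d$ in $n$ variables are generated in degree $O\big(d^{(n-1)(n+4)/2}\big)$.
\end{corollary}

For ternary forms this is $O(d^7)$, while \eqref{eq:derksen} gives $O(d^{18})$.

We do not claim that these exponents are optimal for a fixed non-commutative group. The exponent for $\beta$ in Theorem \ref{th:box} cannot be less than $r$. Indeed, a regular semisimple element of the Lie algebra $\mathfrak g$ has a closed orbit and its stabilizer is a maximal torus $T$. Hence $\beta(G,V\oplus\mathfrak g)\ge\beta(T,V)$ by the lower bound principle of Derksen and Makam \cite{DM}, and \eqref{eq:box} applies. We leave open where the true exponent lies between $r$ and $N$.

All these results come from a Steinitz lemma for polynomials, whose statement needs some notation. Let $G$ be connected, with maximal torus $T$, Borel subgroup $B\supseteq T$ and Weyl group $W$. Let $E$ be the real span of the characters of $T$, of dimension $r$. The roots of $B$ are the positive roots, $\ell$ is their number, and $\Delta$ is the set of simple roots. Thus $N=r+2\ell$. For $x,y\in E$ we write $x\preceq y$ if $y-x$ is a non-negative real combination of simple roots. For a dominant character $\lambda$, we let $V_\lambda$ be the irreducible representation of highest weight $\lambda$ and put $d_\lambda=\dim V_\lambda$.

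Let $\Omega$ be a finite set of dominant characters. A \emph{Steinitz chain with types in $\Omega$} is a family of $G$-submodules $F_k\subseteq R_k$, for $k\ge0$, such that
\begin{enumerate}[label={\rm (S\arabic{*})}]
\item\label{S1} $R_k^G\subseteq F_k$ for $k\ge0$;
\item\label{S2} $F_k\subseteq R_1F_{k-1}$ for $k\ge1$;
\item\label{S3} every irreducible summand of every $F_k$ has its highest weight in $\Omega$.
\end{enumerate}
In words, every invariant can be built up one variable at a time without leaving the types in $\Omega$. For a torus, this amounts to ordering each zero-sum sequence so that its partial sums lie in $\Omega$.

Let $X$ be the set of weights of $R_1=V^*$, and let $P$ be the convex hull of $X\cup\{0\}$. For a root $\gamma$, put $m_\gamma=\max_{w\in X}\langle w,\gamma^\vee\rangle$. Finally set
\begin{equation}\label{eq:param}
t=r+1,\qquad c=(\ell+1)(2r+1),\qquad \Lambda=\frac{c+t}2\sum_{\gamma>0}m_\gamma\,\gamma .
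\end{equation}

\begin{theorem}\label{th:steinitz}
Every representation $V$ of a connected reductive group has a Steinitz chain with types in
$$
\Omega_V=\{\lambda\text{ a dominant character}:\ \lambda\preceq\Lambda+p\text{ for some }p\in tP\}.
$$
\end{theorem}

For a torus we have $\Lambda=0$, and this is the Steinitz lemma with constant $r+1$.

Several ingredients of the proofs are borrowed. Building covariants one form at a time is Gordan's method of transvectants, on which Jordan's work rests. The fractional subsequences that define our chain come from the proof of the Steinitz lemma by Grinberg and Sevast'yanov \cite{GS}. To pass from monomials to highest weight vectors we use Koszul complexes and a vanishing theorem, in the manner of the geometric technique of Kempf and Weyman \cite{Wey}; see \cite{Wey0} for related work on binary forms. The final counting uses nil algebras, as Procesi \cite{Pr} and Razmyslov \cite{Ra} did for invariants of matrices. For $\sigma$ and $\bsep$ it uses the dimension argument familiar from Sch\"utzenberger's theory of weighted automata \cite{Sc}. The new step is Theorem \ref{th:steinitz}.

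Section \ref{sec:lemmas} contains the counting argument and other lemmas. In Section \ref{sec:binary} we prove Theorem \ref{th:binary} by an elementary argument, which is the model for the proof of Theorem \ref{th:steinitz} in Section \ref{sec:steinitz}. The remaining results are deduced in Section \ref{sec:end}.

\section{Preliminary lemmas}\label{sec:lemmas}

Our first lemma replaces the fact that the partial sums of a minimal zero-sum sequence are distinct. It relies on the following theorem of Razmyslov \cite{Ra}: \emph{if an associative algebra over a field of characteristic zero satisfies the identity $y^n=0$, then every product of $n^2$ of its elements is zero.}

\begin{lemma}\label{lem:count}
Suppose that $V$ has a Steinitz chain with types in $\Omega$. Put $M=\sum_{\lambda\in\Omega}d_\lambda^2$ and $D=\sum_{\lambda\in\Omega}d_\lambda$. Then
\begin{enumerate}[label={\rm (\roman{*})}]
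\item $\beta(G,V)\le M$;
\item $\sigma(G,V)\le D$ and $\bsep(G,V)\le2D-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \ref{S1} we have $F_0=\CC$, so $0\in\Omega$. We regard a $G$-linear map $f\colon V_\lambda\to F_k$ as an equivariant polynomial map $V\to V_\lambda^*$ whose coordinates lie in $F_k$.

Let $f$ be such a map, with $k\ge1$ and $\lambda\in\Omega$. Write $F_{k-1}$ as the direct sum of the images of embeddings $f_j\colon V_{\kappa_j}\to F_{k-1}$, with $\kappa_j\in\Omega$. Multiplication maps $\bigoplus_jR_1\otimes V_{\kappa_j}$ onto $R_1F_{k-1}$. By \ref{S2} and complete reducibility, $f$ lifts to this direct sum. This means that $f(v)=\sum_jA^{(j)}(v)f_j(v)$ for some linear equivariant maps $A^{(j)}\colon V\to\Hom(V_{\kappa_j}^*,V_\lambda^*)$. By induction, $f$ is a sum of maps of the form
\begin{equation}\label{eq:path}
v\longmapsto A_k(v)\cdots A_1(v)\,1,
\end{equation}
where $A_i\colon V\to\Hom(V_{\lambda_{i-1}}^*,V_{\lambda_i}^*)$ is linear and equivariant, $\lambda_0=0$, $\lambda_k=\lambda$, and every $\lambda_i$ lies in $\Omega$.

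(i) Let $\mathfrak h$ be the ideal of $R$ generated by the invariants vanishing at $0$. For $\kappa\in\Omega$, let $\mathcal A_\kappa$ be the algebra of equivariant polynomial maps $V\to\End(V_\kappa^*)$ vanishing at $0$. The non-leading coefficients of the characteristic polynomial of an element of $\mathcal A_\kappa$ are invariants vanishing at $0$. By the Cayley--Hamilton theorem, the image of $\mathcal A_\kappa$ in $(R/\mathfrak h)\otimes\End(V_\kappa^*)$ satisfies $y^{d_\kappa}=0$. By Razmyslov's theorem, a product of $d_\kappa^2$ elements of $\mathcal A_\kappa$ has all its entries in $\mathfrak h$.

If $k\ge M$, some $\kappa$ occurs at least $d_\kappa^2+1$ times among $\lambda_0,\dots,\lambda_k$. The factors of \eqref{eq:path} between two successive occurrences multiply to an element of $\mathcal A_\kappa$. So the coordinates of \eqref{eq:path} lie in $\mathfrak h$, and therefore $F_k\subseteq\mathfrak h$.

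If $k>M$, it follows that $R_k^G\subseteq R_1F_{k-1}\subseteq R_1\mathfrak h$. Thus an element of $R_k^G$ can be written as $\sum_ia_ih_i$, where the $a_i$ and $h_i$ are homogeneous of positive degree and the $h_i$ are invariant. After applying the Reynolds operator we may assume that the $a_i$ are invariant too. Hence no generator of degree $k$ is needed.

(ii) Let $U=\bigoplus_{\lambda\in\Omega}V_\lambda^*$, of dimension $D$. Let $u$ span its trivial summand and let $\varepsilon$ be the invariant linear form with $\varepsilon(u)=1$. Call \emph{word of length $k$} a map $\omega(v)=A_k(v)\cdots A_1(v)u$, with the $A_i\colon V\to\End(U)$ linear and equivariant. By \eqref{eq:path} with $\lambda=0$, the functions $\varepsilon\circ\omega$, for $\omega$ of length $k$, span $R_k^G$.

Fix $v\in V$ and let $Z_k$ be the span of the vectors $\omega(v)$, for $\omega$ of length between $1$ and $k$. Then $Z_0=0$, and $Z_{k+1}$ is the sum of the spaces $A(v)(\CC u+Z_k)$ over all linear equivariant $A$. So the increasing sequence $(Z_k)$ is constant from its first repetition on, and $Z_k=Z_D$ for $k\ge D$. If the homogeneous invariants of degrees $1,\dots,D$ vanish at $v$, then $\varepsilon(Z_D)=0$ and $v$ lies in the nullcone.

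Similarly, fix $v,v'\in V$ and let $Z'_k\subseteq U\oplus U$ be the span of the pairs $(\omega(v),\omega(v'))$, for $\omega$ of length between $0$ and $k$. Since $\dim Z'_0=1$, this sequence is constant for $k\ge2D-1$. Hence, if the invariants of degree at most $2D-1$ agree at $v$ and $v'$, all invariants do.
\end{proof}

The combinatorial input is the vertex argument of \cite{GS}. Recall that $t=r+1$.

\begin{lemma}\label{lem:vertex}
Let $w_1,\dots,w_k,p\in E$, and let $\mu$ be a vertex of the polytope
$$
\Big\{\mu\in[0,1]^k:\ \sum_i\mu_i=t,\ \ \sum_i\mu_iw_i=p\Big\}.
$$
Then some $\mu_i$ equals $1$, and at most $2r+1$ of the $\mu_i$ are non-zero.
\end{lemma}

\begin{proof}
There are $t$ linear equations, so at most $t$ coordinates of a vertex lie strictly between $0$ and $1$. These coordinates have sum less than $t$, hence some coordinate equals $1$. If there is no such fractional coordinate, the support has $t$ elements. Otherwise at most $t-1$ coordinates equal $1$, and the support has at most $2t-1$ elements.
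\end{proof}

We also record two standard properties of the order $\preceq$.

\begin{lemma}\label{lem:order}
\begin{enumerate}[label={\rm (\roman{*})}]
\item Let $I\subseteq\Delta$ and $y=\sum_{\alpha\in\Delta}y_\alpha\alpha$. If $y_\alpha\ge0$ for $\alpha\notin I$ and $\langle y,\alpha^\vee\rangle\ge0$ for $\alpha\in I$, then $y\succeq0$.
\item Let $\Gamma\subseteq E$ be compact, convex and $W$-stable. If $x$ is dominant and $x\preceq y$ for some $y\in\Gamma$, then $x\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $y'=\sum_{\alpha\in I}y_\alpha\alpha$. Distinct simple roots pair non-positively, so $\langle y',\alpha^\vee\rangle\ge\langle y,\alpha^\vee\rangle\ge0$ for $\alpha\in I$. The inverse of the Cartan matrix of $I$ has non-negative entries, so $y_\alpha\ge0$ for $\alpha\in I$.

(ii) Use a $W$-invariant scalar product. If $\xi\in E$ has dominant conjugate $\xi^+$, then
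$$
(x,\xi)\le(x,\xi^+)\le(y,\xi^+)\le\max_{z\in\Gamma}\,(z,\xi^+)=\max_{z\in\Gamma}\,(z,\xi).
$$
So no hyperplane separates $x$ from $\Gamma$.
\end{proof}

In particular, the set $\Omega_V$ is finite.

We turn to the vanishing results. Let $\nn$ be the Lie algebra of the unipotent radical of $B$. Fix a dominant character $\lambda$. For a finite-dimensional $B$-module $M$, write
$$
h^q(M)=H^q(\nn,M)_\lambda
$$
for the part of weight $\lambda$ of the Lie algebra cohomology. Thus $h^0(M)$ is the space of vectors of weight $\lambda$ killed by $\nn$, and $h^q=0$ for $q>\ell$. Short exact sequences of $B$-modules give long exact sequences.

Fix also $I\subseteq\Delta$, and let $Q\supseteq B$ be the parabolic subgroup whose Levi factor $L\supseteq T$ has simple roots $I$. We call a $Q$-module \emph{small} if each of its weights $w$ satisfies
$$
\langle w,\alpha^\vee\rangle\le\langle\lambda,\alpha^\vee\rangle\qquad\text{for all }\alpha\in\Delta\setminus I .
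$$

\begin{lemma}\label{lem:kostant}
If $M$ is a small finite-dimensional $Q$-module and $Y$ is a representation of $G$, then $h^q(Y\otimes M)=0$ for all $q\ge1$.
\end{lemma}

\begin{proof}
Let $\uu$ be the Lie algebra of the unipotent radical of $Q$, and let $\rho$ be half the sum of the positive roots. By Kostant's theorem \cite{Ko}, each irreducible $L$-summand of $H^b(\uu,V_\kappa)$ has highest weight $\tau(\kappa+\rho)-\rho$ for some $\tau\in W$ of length $b$. If $b\ge1$, such a weight is not dominant for $G$.

By passing to composition factors, we may assume that $M$ is irreducible, so that $\uu$ acts trivially on it. The Hochschild--Serre spectral sequence then computes $h^q(Y\otimes M)$ from the spaces
$$
H^a\big(\nn/\uu,\ H^b(\uu,Y)\otimes M\big)_\lambda,\qquad a+b=q .
$$
Those with $a\ge1$ vanish, by Kostant's theorem for $L$ and its Borel subgroup, because $\lambda$ is dominant for $L$. Suppose that the one with $a=0$ is non-zero. Then $\lambda$ is a highest weight of the $L$-module $H^q(\uu,Y)\otimes M$. Hence $\lambda=\eta+w$, where $\eta$ is a highest weight of $H^q(\uu,Y)$ and $w$ is a weight of $M$. Now $\langle\eta,\alpha^\vee\rangle\ge0$ for $\alpha\in I$ because $\eta$ is a highest weight for $L$, and for $\alpha\in\Delta\setminus I$ because $M$ is small. So $\eta$ is dominant for $G$, which is impossible since $q\ge1$.
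\end{proof}

\begin{lemma}\label{lem:tor}
Let $K$ be a finitely generated graded $R$-module with a compatible rational action of $Q$. If $\Tor_p^R(K,\CC)$ is small for $0\le p<\ell$, then $h^1(K_k)=0$ for every $k$.
\end{lemma}

\begin{proof}
All tensor products are over $\CC$. Consider the Koszul complex on $R\otimes K$ of the operators $x\otimes1-1\otimes x$, for $x\in R_1$. Its terms are $R\otimes\bigwedge^pR_1\otimes K$, and it is a $Q$-equivariant resolution of $K$. Its part $C$ of total degree $k$ is therefore a finite resolution of $K_k$ by finite-dimensional $Q$-modules. Place the $p$-th term in cohomological degree $-p$ and extend $h^q$ to complexes by hypercohomology. Then $h^1(K_k)=h^1(C)$.

Filter $C$ by the subcomplexes in which the first tensor factor has degree at least $j$. The $j$-th successive quotient is $R_j$ tensored with the part of degree $k-j$ of the ordinary Koszul complex of $K$. Its homology modules are $R_j\otimes\Tor_p^R(K,\CC)_{k-j}$. So $h^1$ of this quotient vanishes provided that
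$$
h^{p+1}\big(R_j\otimes\Tor_p^R(K,\CC)_{k-j}\big)=0\qquad\text{for all }p\ge0 .
$$
This holds by Lemma \ref{lem:kostant} if $p<\ell$, and because $\dim\nn=\ell$ if $p\ge\ell$. The long exact sequences of the filtration now give $h^1(C)=0$.
\end{proof}

\section{Proof of Theorem \ref{th:binary}}\label{sec:binary}

Here $G=\SL_2$, weights are integers, and $e$ denotes the raising operator, which increases weights by $2$. Let $F_k$ be the sum of the irreducible submodules of $R_k$ of highest weight at most $d$. We claim that these modules form a Steinitz chain with types in $\{0,\dots,d\}$. The theorem then follows from Lemma \ref{lem:count}, since $d_\lambda=\lambda+1$. Only \ref{S2} needs proof. As $R_1F_{k-1}$ is a submodule, it suffices to show that it contains every highest weight vector $f\in R_k$ of weight $\lambda\le d$.

Let $Y\subseteq R_1$ be the span of the vectors of weight at least $\lambda-d$. It is stable under $e$. Choose a basis of $R_1$ consisting of weight vectors. Each monomial of $f$ has weight $\lambda\ge0$, so it contains a variable of non-negative weight, and this variable lies in $Y$. Hence $f$ has a preimage $f'$ of weight $\lambda$ under the multiplication map $Y\otimes R_{k-1}\to R_k$. Let $K$ be the kernel of this map. Then $ef'$ is an element of $K$ of weight $\lambda+2$.

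We show that $e$ maps the weight space $\lambda$ of $K$ onto its weight space $\lambda+2$. If $k=1$ then $K=0$. If $k\ge2$, exactness of the Koszul complex shows that $K$ is the image of $Y\otimes Y\otimes R_{k-2}$ under
$$
x\otimes y\otimes g\longmapsto x\otimes yg-y\otimes xg .
$$
This map preserves weights and commutes with $e$, so it is enough to prove the same surjectivity for $Y\otimes Y\otimes R_{k-2}$.

Decompose $R_1$ into irreducible modules, of highest weights $d_i\le d$. The space $Y$ is obtained by deleting from the $i$-th summand its $c_i$ lowest weights. A deleted weight $-d_i+2j<\lambda-d$ has $2j<\lambda$, so $c_i\le\lceil\lambda/2\rceil$. As a graded space with the operator $e$, what remains of the $i$-th summand is the irreducible module of highest weight $d_i-c_i$, with all weights raised by $c_i$. Therefore $Y\otimes Y\otimes R_{k-2}$ is a direct sum of $\SL_2$-modules with weights raised by amounts $c_i+c_{i'}\le\lambda+1$. In any $\SL_2$-module, $e$ maps the weight space $j$ onto the weight space $j+2$ as soon as $j\ge-1$. This gives the required surjectivity.

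After subtracting from $f'$ a suitable element of $K$, we obtain a preimage $\tilde f=\sum_xx\otimes f_x$ of $f$ which has weight $\lambda$ and is killed by $e$. Here $x$ runs over a basis of weight vectors of $Y$. Each $f_x$ has weight $\lambda-\wt(x)\le d$. The equation $e\tilde f=0$ shows that the span of the $f_x$ is stable under $e$. So the submodule it generates is obtained by lowering operators alone, and has no weight greater than $d$. Thus $f_x\in F_{k-1}$ and $f=\sum_xxf_x\in R_1F_{k-1}$. \qed

\section{Proof of Theorem \ref{th:steinitz}}\label{sec:steinitz}

We follow the same plan. As in \cite{GS}, however, the condition defining the chain will depend on all the factors of a monomial, and not only on its total weight.

Fix a basis of $R_1$ consisting of weight vectors, which we call variables. A monomial is written $x_1\cdots x_k$, with repetitions allowed. Since $X$ is $W$-stable, the function $\gamma\mapsto m_\gamma$ is $W$-invariant, and $|\langle w,\gamma^\vee\rangle|\le m_\gamma$ for $w\in X$. The reflection in a simple root $\alpha$ permutes the other positive roots. Hence \eqref{eq:param} gives
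\begin{equation}\label{eq:Lambda}
\Lambda\succeq0\qquad\text{and}\qquad\langle\Lambda,\alpha^\vee\rangle=(c+t)\,m_\alpha\quad\text{for }\alpha\in\Delta .
\end{equation}

\subsection{Definition of the chain}

For $k\ge t$, call a monomial $x_1\cdots x_k$ \emph{admissible} if there is $\nu\in[0,1]^k$ such that
\begin{equation}\label{eq:adm}
\sum_i\nu_i=k-t\qquad\text{and}\qquad\sum_i\nu_i\wt(x_i)\preceq\Lambda .
\end{equation}
Let $S_k$ be the span of the admissible monomials of degree $k$, and let $F_k$ be the largest $G$-submodule of $R_k$ contained in $S_k$. Taking $\nu=0$ shows that $F_t=R_t$. For $k<t$ we put $F_k=R_k$.

A root vector for the root $\gamma$ acts on $R$ as a derivation. It sends a monomial to a combination of monomials in each of which one factor has been replaced by a variable whose weight is larger by $\gamma$. If $\gamma$ is negative, \eqref{eq:adm} persists with the same $\nu$. Thus
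\begin{equation}\label{eq:lower}
S_k\text{ is stable under the negative root vectors.}
\end{equation}

Every monomial of weight $0$ and degree $k\ge t$ is admissible: take $\nu_i=1-t/k$ for all $i$. This proves \ref{S1}. If an admissible monomial has weight $\lambda$, then
$$
\lambda\preceq\Lambda+\sum_i(1-\nu_i)\wt(x_i),
$$
and the last sum lies in $tP$. For $k<t$, all weights of $R_k$ lie in $tP$. This proves \ref{S3}.

Property \ref{S2} is clear for $k\le t$. From now on we fix $k>t$ and a highest weight vector $f\in F_k$, of weight $\lambda$. It suffices to prove that $f\in R_1F_{k-1}$.

\subsection{Two monomial modules}

A \emph{certificate} for a list of variables $x_1,\dots,x_j$, of any length, is a vector $\mu\in[0,1]^j$ such that
\begin{equation}\label{eq:cert}
\sum_i\mu_i=t\qquad\text{and}\qquad \Lambda-\lambda+\sum_i\mu_i\wt(x_i)\succeq0 .
\end{equation}
Let $J\subseteq R$ be the span of the monomials having a certificate. Let $\tilde J\subseteq R_1\otimes R$ be the span of the tensors $x_1\otimes x_2\cdots x_j$ such that $x_1,\dots,x_j$ has a certificate with $\mu_1=1$. We grade $\tilde J$ by total degree. A certificate can be extended by zeros, so $J$ and $\tilde J$ are $R$-modules. Multiplication defines a homomorphism $\tilde J\to J$, whose kernel we call $K$.

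The monomials of $f$ are admissible and have weight $\lambda$. Putting $\mu_i=1-\nu_i$ in \eqref{eq:adm}, we see that $f\in J$.

\begin{lemma}\label{lem:onto}
The map $\tilde J\to J$ is onto, and $\Tor_p^R(K,\CC)$ vanishes in degrees greater than $(p+2)(2r+1)$.
\end{lemma}

\begin{proof}
Given a certificate $\mu$, consider the polytope of Lemma \ref{lem:vertex} that contains it, with $w_i=\wt(x_i)$. All its points are certificates, and any vertex has a coordinate equal to $1$. This proves surjectivity.

A vertex is supported on at most $2r+1$ indices. If $\mu_1=1$, we can choose the vertex in the face where the first coordinate is $1$. Consequently $J$ is a monomial ideal generated in degree at most $2r+1$. Likewise $\tilde J=\bigoplus_xx\otimes J_x$, where $x$ runs over the variables and each $J_x$ is a monomial ideal generated in degree at most $2r$.

The $p$-th term of the Taylor resolution of a monomial ideal has a basis whose degrees are those of the least common multiples of $p+1$ generators \cite[Exercise 17.11]{Ei}. So $\Tor_p^R(J,\CC)$ and $\Tor_p^R(\tilde J,\CC)$ vanish in degrees greater than $(p+1)(2r+1)$. We conclude by the exact sequence
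$$
\Tor_{p+1}^R(J,\CC)\longrightarrow\Tor_p^R(K,\CC)\longrightarrow\Tor_p^R(\tilde J,\CC).
$$
\end{proof}

If $\lambda$ is far from the walls of the dominant chamber, this is enough to apply Lemma \ref{lem:tor} with $Q=B$. The shift by $\Lambda$ was introduced to deal with the walls that are close to $\lambda$. Put
$$
I=\{\alpha\in\Delta:\ \langle\lambda,\alpha^\vee\rangle<c\,m_\alpha\},
$$
and let $Q$ be the corresponding parabolic subgroup.

\begin{lemma}\label{lem:stable}
The modules $J$, $\tilde J$ and $K$ are stable under $Q$.
\end{lemma}

\begin{proof}
It suffices to treat $J$ and $\tilde J$. They are $T$-stable and $Q$ is connected, so we need only consider the root vector of a root $\gamma$ of $Q$. The coefficients of $\gamma$ on $\Delta\setminus I$ are non-negative.

Let $\mu$ be a certificate for $x_1,\dots,x_j$. Let $x'_1,\dots,x'_j$ be obtained by replacing one variable $x_a$ by a variable of weight $\wt(x_a)+\gamma$, and put
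$$
y=\Lambda-\lambda+\sum_i\mu_i\wt(x'_i).
$$
This vector exceeds the one in \eqref{eq:cert} by $\mu_a\gamma$. So it is a combination of simple roots with non-negative coefficients on $\Delta\setminus I$. For $\alpha\in I$, we obtain from \eqref{eq:Lambda} that
$$
\langle y,\alpha^\vee\rangle\ge(c+t)\,m_\alpha-c\,m_\alpha-t\,m_\alpha=0 .
$$
By Lemma \ref{lem:order} (i), $y\succeq0$. Thus the same $\mu$ is a certificate for $x'_1,\dots,x'_j$. This proves the stability of both $J$ and $\tilde J$.
\end{proof}

\subsection{Lifting the highest weight vector}

The part of degree $j$ of $\Tor_p^R(K,\CC)$ is a subquotient of $\bigwedge^pR_1\otimes K_{j-p}$, so its weights are sums of $j$ elements of $X$. If $p<\ell$, then by Lemma \ref{lem:onto} only degrees $j\le c$ occur. Each weight $w$ of $\Tor_p^R(K,\CC)$ then satisfies
$$
\langle w,\alpha^\vee\rangle\le c\,m_\alpha\le\langle\lambda,\alpha^\vee\rangle\qquad\text{for }\alpha\in\Delta\setminus I .
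$$
So these modules are small, and Lemma \ref{lem:tor} gives $h^1(K_k)=0$. It follows that $h^0(\tilde J_k)\to h^0(J_k)$ is onto. Hence there is an element
$$
\tilde f=\sum_xx\otimes f_x\in\tilde J_k,
$$
of weight $\lambda$ and killed by $\nn$, such that $f=\sum_xxf_x$. It remains to show that each $f_x$ lies in $F_{k-1}$.

Let $x_2\cdots x_k$ be a monomial occurring in $f_{x_1}$. The list $x_1,\dots,x_k$ has total weight $\lambda$ and has a certificate with $\mu_1=1$. Therefore
$$
\sum_{i=2}^k(1-\mu_i)=k-t\qquad\text{and}\qquad\sum_{i=2}^k(1-\mu_i)\wt(x_i)\preceq\Lambda .
$$
Put $\theta=(k-1-t)/(k-t)\in[0,1]$ and $\nu_i=\theta(1-\mu_i)$ for $2\le i\le k$. Then $\sum\nu_i=k-1-t$ and $\sum\nu_i\wt(x_i)\preceq\theta\Lambda\preceq\Lambda$. So $x_2\cdots x_k$ is admissible, and all the $f_x$ lie in $S_{k-1}$.

The $f_x$ are weight vectors, and their span is stable under $\nn$ because $\nn$ kills $\tilde f$. By the Poincar\'e--Birkhoff--Witt theorem, the $G$-module they generate is obtained from their span by applying negative root vectors. By \eqref{eq:lower} this module is contained in $S_{k-1}$, and hence in $F_{k-1}$. This proves \ref{S2} and the theorem. \qed

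\section{Proofs of Theorems \ref{th:main} and \ref{th:box} and of Corollary \ref{cor:forms}}\label{sec:end}

It remains to estimate the sums in Lemma \ref{lem:count} for $\Omega=\Omega_V$.

\begin{proof}[Proof of Theorem \ref{th:box}]
We may assume that the norm is $W$-invariant. The set $\Lambda+tP$ lies in a ball of radius $O(m)$ centred at $0$, and so does $\Omega_V$ by Lemma \ref{lem:order} (ii). Thus $|\Omega_V|=O(m^r)$, and Weyl's dimension formula gives $d_\lambda=O(m^\ell)$ for $\lambda\in\Omega_V$. By Theorem \ref{th:steinitz} and Lemma \ref{lem:count}, we have $\beta=O(m^{r+2\ell})$ and $\bsep=O(m^{r+\ell})$.
\end{proof}

For Theorem \ref{th:main} we use Kazarnovskii's formula \cite{Ka}; see also \cite[Chapter 4]{DK}. It states that the degree of a connected reductive group $G$ in a faithful representation is
\begin{equation}\label{eq:kaz}
\deg G=\kappa_G\int_P\ \prod_{\gamma>0}\langle x,\gamma^\vee\rangle^2\,dx,
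\end{equation}
where $\kappa_G>0$ does not depend on the representation. We only need the consequence that replacing $P$ by $sP$ multiplies the degree by $s^N$.

\begin{proof}[Proof of Theorem \ref{th:main}]
The case $N=0$ is Noether's theorem. Let $N\ge1$, and suppose first that $G$ is connected.

We begin by translating $\Omega_V$ into a dilate of $P$. As $V$ is faithful, $P$ has non-empty interior in $E$. Its centroid $z_0$ is fixed by $W$. By a classical inequality of Minkowski and Radon, $z_0-P\subseteq r(P-z_0)$, and hence $P-P\subseteq t(P-z_0)$. Each vector $m_\gamma\gamma$ is the difference between an element of $X$ and its reflection, so it lies in $P-P$. Put $a=(c+t)\ell t$ and $z=az_0$. Since $P-z_0$ is convex and contains $0$, it follows from \eqref{eq:param} that $\Lambda\in aP-z$. Lemma \ref{lem:order} (ii) now gives
$$
\Omega_V\subseteq(a+t)P-z .
$$

The point $z$ need not be a character. By Carath\'eodory's theorem we can write $z=\sum_{i=1}^ta_iw_i$, with $a_i\ge0$ and $w_i\in X\cup\{0\}$. The character $\sum_i\lceil a_i\rceil w_i$ lies in the $W$-stable set $z+tP$, and so does its dominant conjugate $\eta$. Thus
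$$
\Omega_V+\eta\subseteq sP,\qquad\text{where }s=a+2t .
$$
By Weyl's dimension formula, $d_\lambda\le d_{\lambda+\eta}$. So Theorem \ref{th:steinitz} and Lemma \ref{lem:count} give $\beta(G,V)\le M'$, where $M'$ is the sum of $d_\lambda^2$ over all dominant characters $\lambda\in sP$.

Let $V'$ be the direct sum of the $V_\lambda^*$ over these characters. It contains every irreducible summand of $V$, so it is faithful, and its polytope is $sP$. By \eqref{eq:kaz}, the image of $G$ in $\End(V')$ has degree $s^N\deg G$. By Burnside's theorem, the linear span of this image has dimension $M'$, so its affine span has dimension at least $M'-1$. The degree of an irreducible variety exceeds its codimension in its affine span \cite[Corollary 18.12]{Ha}. Hence
$$
\beta(G,V)\le M'\le s^N\deg G+N .
$$

If $\ell=0$, then $s=2(N+1)\le4N$. If $\ell\ge1$, then $t\le N$, $2\ell\le N-1$ and $c+t\le(\ell+2)(2r+1)\le2N^2$, so that $s=((c+t)\ell+2)t\le N^4$. In both cases $s\le4N^4$, and therefore $s^N\deg G+N\le(2N)^{4N}\deg G$.

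Finally let $G$ be arbitrary, with identity component $G^0$ of index $q$. We use the standard relative form of Noether's bound. Let $Y$ be the space of $G^0$-invariants of degree at most $\beta(G^0,V)$. It is a representation of $G/G^0$, and its symmetric algebra maps onto $R^{G^0}$. Hence the $G/G^0$-invariants of this symmetric algebra map onto $R^G$. By Noether's theorem, $\beta(G,V)\le q\,\beta(G^0,V)$. The components of $G$ are images of $G^0$ under linear automorphisms of $\End(V)$, so $\deg G=q\deg G^0$. The theorem follows.
\end{proof}

For the corollary we need a linear version of the first inequality in \eqref{eq:derksen}. It follows directly from two known theorems, and we claim no novelty for it. Boutot \cite{Bo} proved that $R^G$ has rational singularities. Lipman and Teissier \cite{LT} proved that, in a local ring of dimension $q\ge1$ with a rational singularity, the integral closure of $\mathfrak a^q$ is contained in $\mathfrak a$ for every ideal $\mathfrak a$.

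\begin{lemma}\label{lem:BS}
One has $\beta(G,V)\le\sigma(G,V)\dim R^G$.
\end{lemma}

\begin{proof}
Put $\sigma=\sigma(G,V)$ and $q=\dim R^G$. We may assume $q\ge1$. Let $S$ and $\mathfrak a$ be the subalgebra and the ideal of $R^G$ generated by the homogeneous invariants of degrees $1,\dots,\sigma$. These cut out the nullcone. So, by Hilbert's theorem, $R^G$ is finite over $S$ and $\mathfrak a$ is primary to the homogeneous maximal ideal.

Let $f\in R_k^G$ with $k>q\sigma$. Then $f^j+a_1f^{j-1}+\dots+a_j=0$ for some homogeneous $a_i\in S$ of degree $ik$. Such an $a_i$ lies in $\mathfrak a^{iq}$, so $f$ is integral over $\mathfrak a^q$. By the theorems just quoted, $f$ belongs to $\mathfrak a$ after localization at the homogeneous maximal ideal. As $\mathfrak a$ is primary, $f\in\mathfrak a$. Since $k>\sigma$, this shows that $f$ is a sum of products of invariants of smaller degree.
\end{proof}

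\begin{proof}[Proof of Corollary \ref{cor:forms}]
For $\SL_n$ we have $(N+r)/2=(n-1)(n+2)/2$. The space $V$ of forms of degree $d$ has weights of norm $O(d)$, and $\dim R^G\le\dim V=O(d^{n-1})$. Now apply Theorem \ref{th:box} and Lemma \ref{lem:BS}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} J.-F. Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. \textbf{88} (1987), 65--68.

\bibitem{CDG} K. Cziszter, M. Domokos and A. Geroldinger, \emph{The interplay of invariant theory with multiplicative ideal theory and with arithmetic combinatorics}, in: Multiplicative Ideal Theory and Factorization Theory, Springer, 2016, 43--95.

\bibitem{De} H. Derksen, \emph{Polynomial bounds for rings of invariants}, Proc. Amer. Math. Soc. \textbf{129} (2001), 955--963.

\bibitem{DK} H. Derksen and G. Kemper, \emph{Computational Invariant Theory}, 2nd ed., Springer, 2015.

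\bibitem{DM} H. Derksen and V. Makam, \emph{An exponential lower bound for the degrees of invariants of cubic forms and tensor actions}, Adv. Math. \textbf{368} (2020), 107136.

\bibitem{DGS} P. Diaconis, R. L. Graham and B. Sturmfels, \emph{Primitive partition identities}, in: Combinatorics, Paul Erd\H{o}s is Eighty, Vol.~2, J\'anos Bolyai Math. Soc., 1996, 173--192.

\bibitem{Ei} D. Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Springer, 1995.

\bibitem{GP1} B. Girard and A. Plagne, \emph{The Davenport constant of balls and boxes}, arXiv:2510.20412.

\bibitem{GP2} B. Girard and A. Plagne, \emph{The Davenport constant of an interval: a proof that $\DD=\chi$}, arXiv:2601.07950.

\bibitem{GS} V. S. Grinberg and S. V. Sevast'yanov, \emph{Value of the Steinitz constant}, Funct. Anal. Appl. \textbf{14} (1980), 125--126.

\bibitem{Ha} J. Harris, \emph{Algebraic Geometry: A First Course}, Springer, 1992.

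\bibitem{Jo} C. Jordan, \emph{M\'emoire sur les covariants des formes binaires}, J. Math. Pures Appl. (3) \textbf{2} (1876), 177--232; second memoir, ibid. \textbf{5} (1879), 345--378.

\bibitem{Ka} B. Ya. Kazarnovskii, \emph{Newton polyhedra and the Bezout formula for matrix-valued functions of finite-dimensional representations}, Funct. Anal. Appl. \textbf{21} (1987), 319--321.

\bibitem{Ko} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. \textbf{74} (1961), 329--387.

\bibitem{KOW} S. Kuhlmann, T. Oertel and N. Wengiel, \emph{Davenport constants of high-dimensional integer sets}, arXiv:2611.14140.

\bibitem{LT} J. Lipman and B. Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c{c}on--Skoda about integral closures of ideals}, Michigan Math. J. \textbf{28} (1981), 97--116.

\bibitem{No} E. Noether, \emph{Der Endlichkeitssatz der Invarianten endlicher Gruppen}, Math. Ann. \textbf{77} (1916), 89--92.

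\bibitem{PT} A. Plagne and S. Tringali, \emph{The Davenport constant of a box}, Acta Arith. \textbf{171} (2015), 197--219; arXiv:1405.4363.

\bibitem{Po} V. L. Popov, \emph{Constructive invariant theory}, Ast\'erisque \textbf{87--88} (1981), 303--334.

\bibitem{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. \textbf{19} (1976), 306--381.

\bibitem{Ra} Yu. P. Razmyslov, \emph{Trace identities of full matrix algebras over a field of characteristic zero}, Math. USSR Izv. \textbf{8} (1974), 727--760.

\bibitem{Sc} M. P. Sch\"utzenberger, \emph{On the definition of a family of automata}, Information and Control \textbf{4} (1961), 245--270.

\bibitem{We} D. L. Wehlau, \emph{Constructive invariant theory for tori}, Ann. Inst. Fourier \textbf{43} (1993), 1055--1066.

\bibitem{Wey0} J. Weyman, \emph{Gordan ideals in the theory of binary forms}, J. Algebra \textbf{161} (1993), 370--391.

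\bibitem{Wey} J. Weyman, \emph{Cohomology of Vector Bundles and Syzygies}, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
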